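\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Ba}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Per}{Per}
\title{\textbf{Absence of binding for magnetic monopoles\\ with a heavy Higgs field}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the $SU(2)$ Yang--Mills--Higgs energy on $\R^3$, whose solitons are the
't~Hooft--Polyakov monopoles. We prove that they do not bind when the Higgs mass is large:
the infimum of the energy in charge $k$ is $|k|$ times the infimum in charge one, and it is
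attained only for $|k|\le1$. The threshold on the mass does not depend on $k$. On the way we
solve the problem with infinite Higgs mass, where the spherically symmetric monopole turns
out to be a global minimizer.
\end{abstract}

\section{Introduction and main results}

\begin{center}\textsc{The Yang--Mills--Higgs energy}\end{center}

We identify $\mathfrak{su}(2)$ with $(\R^3,\times)$. A configuration consists of a gauge
potential $A=(A_1,A_2,A_3)$ and a Higgs field $\Phi$, with
$A_i,\Phi\in H^1_{\rm loc}(\R^3,\R^3)$. We write
\[
D_i=\partial_i+A_i\times,\qquad F_{ij}=\partial_iA_j-\partial_jA_i+A_i\times A_j,\qquad
B_i=\tfrac12\epsilon_{ijl}F_{jl}.
\]
The energy and the magnetic charge are
\[
\cE_m(A,\Phi)=\int_{\R^3}\frac{|B|^2}2+\frac{|D\Phi|^2}2+\frac{m^2}8(1-|\Phi|^2)^2,
\qquad k=\frac1{4\pi}\int_{\R^3}B\cdot D\Phi .
\]
Here $m$ is the Higgs mass in units of the mass of the vector bosons. For $m=\infty$ the
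potential is replaced by the constraint $|\Phi|=1$ a.e. The charge of a configuration of
finite energy is an integer \cite{Gr}. Let $E_m(k)$ be the infimum of $\cE_m$ in charge $k$.
Changing the sign of $\Phi$ shows that $E_m(-k)=E_m(k)$.

\begin{center}\textsc{Existence of minimizers}\end{center}

In the limit $m=0$ the Higgs attraction cancels the magnetic repulsion, and there are
minimizers of every charge \cite{JT}. For $m>0$ the attraction has finite range. One
therefore expects that like monopoles repel, so that no minimizer exists for $|k|\ge2$.
This is supported by a computation of the force at large distance \cite{GJPW}, and by
numerical work on axially symmetric solutions, up to $m=\infty$ \cite{KKT}. It is the
counterpart for monopoles of the conjecture of Jaffe and Taubes on type II vortices
\cite{JT}, which Rivi\`ere proved for minimizers at large coupling \cite{Ri}.

For $m>0$, the monopole of 't~Hooft and Polyakov \cite{tH,Po} was constructed by minimizing
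among spherically symmetric fields, in works of Tyupkin--Fateev--Shvarts, Plohr and
Dostoglou. Non-minimal solutions of charge zero were found in \cite{ST}. We refer to
\cite{CFL} for an account of these results, and for an energy gap theorem. We know of no
published proof of the absence of binding for any $m>0$.

For $m=\infty$ the spherically symmetric monopole is
\begin{equation}\label{radial}
\Phi=-\frac x{|x|},\qquad A_i=\big(1-K(|x|)\big)\frac{\mathbf e_i\times x}{|x|^2},
\end{equation}
where $K$ realizes the minimum in
\begin{equation}\label{Estar}
E_*:=4\pi\min_{K(0)=1}\int_0^\infty\Big(K'^2+K^2+\frac{(1-K^2)^2}{2t^2}\Big)dt .
\end{equation}
It has charge $1$ and energy $E_*$. Numerically $E_*\approx1.787\times4\pi$ \cite{KKT}; we
do not use this value. Our first result solves the limit problem.

\begin{theorem}\label{thm:limit}
We have $E_\infty(k)=|k|E_*$ for all $k\in\mathbb Z$. In particular \eqref{radial} minimizes
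$\cE_\infty$ among all configurations of charge one. There is no minimizer for $|k|\ge2$.
\end{theorem}

The main theorem states that the absence of binding holds exactly at finite mass.

\begin{theorem}\label{thm:main}
There exists $m_0<\infty$ such that, for all $m\ge m_0$ and all $k\in\mathbb Z$,
\[
E_m(k)=|k|\,E_m(1),
\]
and $E_m(k)$ is attained if and only if $|k|\le1$.
\end{theorem}

\begin{remark}
We do not compute $m_0$, and our argument does not cover $0<m<m_0$. We make no claim about
uniqueness in charge one, or about critical points which are not minimizers.
\end{remark}

The scheme of the proof is the one by which Sok \cite{Sok} excluded two-electron ground
states in the Bogoliubov--Dirac--Fock model. One passes to a limit functional without
binding, and deduces that a state of low energy is made of unit lumps far apart. The error
made in this limit does not decay with the distance, so it may exceed the repulsion. One
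therefore compares each lump with the \emph{exact} one-particle energy, with a localisation
error smaller than the Coulomb interaction.

There are two new difficulties. First, Sok could quote the result for his limit functional
from \cite{FLST}, whereas we must prove Theorem \ref{thm:limit}. We use a Bogomolny identity
whose coefficients depend on the distance to suitable singular points of $\Phi$. There may be
many singular points, of both signs, and they are selected by a combinatorial argument on
cuts. Second, for large $k$ some lumps need not be isolated. We show that they carry an excess
of energy which pays for the error made on them.

Several tools are borrowed. The use of integer point sources goes back to Brezis, Coron and
Lieb \cite{BCL}. The uncrossing of cuts is standard in network theory \cite{NI}. Our growth of
balls is related to the constructions of \cite{GW,Je,Sa}, and testing with the potential of
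the nearest charge is inspired by \cite{LY}. Lemma \ref{lem:reg} is of the type proved in
\cite{CS}, and the averaging in Section \ref{sec:unit} is a form of Struwe's monotonicity trick.

\begin{remark}
We choose a small number $\varepsilon_0$, then a large $L$, then a large $R\ge20L$, and finally
$m_0$. We put $\eta=(\log m)^{-1/9}$. The constants $C,c$ and those implied by $\lesssim$ never
depend on $R$, $m$, $k$ or the configuration. They may depend on $\varepsilon_0$ and $L$, unless
they are called absolute. The closed ball is written $\Ba(x,r)$.
\end{remark}

Section \ref{sec:model} reduces the problem to regular configurations, and Section
\ref{sec:limit} describes the profile $K$. Section \ref{sec:tools} contains the arguments on
cuts, balls and gluing. The theorems are proved in Section \ref{sec:loc}. Three technical proofs
are left to the appendices.

\section{Presentation of the model}\label{sec:model}

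\subsection{The abelian field}

Put $b_i=\Phi\cdot B_i$ and $q=B\cdot D\Phi$. The Bianchi identity gives $\dv b=q$. On an open
set where $\Phi$ is in $H^2_{\rm loc}$ and does not vanish, we write $h=|\Phi|$, $n=\Phi/h$ and
\[
\omega_i=\tfrac12\epsilon_{ijl}\,n\cdot(D_jn\times D_ln),\qquad|\omega|\le\tfrac12|Dn|^2 .
\]
Let $\omega^0$ be the same expression with $A=0$. The field of 't~Hooft \cite{tH} is
\begin{equation}\label{f}
f:=n\cdot B-\omega=\curl(n\cdot A)-\omega^0 .
\end{equation}
It is in $L^2_{\rm loc}$ and divergence free. Its flux through a closed surface is
$-4\pi\deg n\in4\pi\mathbb Z$. All such local identities are checked on smooth fields and extend
by density.

\subsection{Form of a regularised configuration}

Let $2\le m<\infty$ and let $(A,\Phi_0)$ have finite energy. If $\Psi,D\Psi\in L^2$, then
$\int B\cdot D\Psi=0$, so adding $\Psi$ to $\Phi_0$ preserves the charge. Projecting $\Phi_0$ on
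the unit ball is such a change and lowers the energy. We thus assume $|\Phi_0|\le1$.

By the direct method there is $\Phi=\Phi_0+\Psi$ which minimizes
$\cE_m(A,\Phi_0+\Psi)+\frac12\|\Psi\|_2^2$, with $A$ fixed. Projecting again gives $|\Phi|\le1$.
With $\Delta_A=\sum D_iD_i$, $v=\frac12(1-|\Phi|^2)$ and $V=\frac12m^2v^2$, we have
\begin{equation}\label{EL}
\Delta_A\Phi=\Psi-m^2v\Phi ,
\end{equation}
\begin{equation}\label{e}
\int e\le\cE_m(A,\Phi_0),\qquad e:=\tfrac12|B|^2+\tfrac12|D\Phi|^2+V+\tfrac12|\Psi|^2 .
\end{equation}
Since $A\in L^6_{\rm loc}$, elliptic regularity gives $\Phi\in W^{1,3}_{\rm loc}$, and then
$\Phi\in H^2_{\rm loc}$. We call $(A,\Phi)$ \emph{regularised}. Its energy concentrates on the
compact set
\[
S=\Big\{y:\ \int_{\Ba(y,4)}e\ge\varepsilon_0\Big\}.
\]

\begin{lemma}\label{lem:reg}
Let $\varepsilon_0$ be small and $y\notin S$. On $\Ba(y,1)$ we have $h\ge\frac12$ and, with
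absolute constants,
\[
1-h\lesssim m^{-1/4},\qquad
\|D\Phi\|^2_{L^6(\Ba(y,1))}+\|\Delta_A\Phi\|^2_{L^2(\Ba(y,1))}\lesssim\int_{\Ba(y,4)}e .
\]
\end{lemma}

This is proved in Appendix \ref{app:reg}. Thus $f$ is defined outside $S$, where
$|b-f|\lesssim v|B|+|D\Phi|^2\lesssim e$. In particular the flux of $f$ at infinity is $4\pi k$.

\section{The limit functional}\label{sec:limit}

Let $K$ be a minimizer in \eqref{Estar}. For $t>0$ we set
\[
s=-\frac{K'}K,\qquad w=1-s^2,\qquad p=\frac{1-K^2}{t^2},\qquad Q(t)=\int_t^\infty rp(r)^2dr .
\]

\begin{lemma}\label{lem:profile}
There is a minimizer with $0<K<1$ on $(0,\infty)$, and it decays exponentially. The function $s$
increases from $0$ to $1$, with $s'=p-w>0$. Moreover $Q(0)=1$, the function $Q$ is comparable to
$(1+t^2)^{-1}$, and
\begin{equation}\label{wQ}
w\ge\tfrac23Q,\qquad E_*=4\pi\Big(1+\int_0^\infty\big(w-\tfrac12Q\big)dt\Big).
\end{equation}
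For $r\ge1$,
\begin{equation}\label{tail}
1-s(r)+\int_r^\infty\big(w-\tfrac12t^2p^2\big)dt=\int_r^\infty\frac{1-K^4}{2t^2}dt
\ge\frac1{2r}-\frac C{r^2}.
\end{equation}
\end{lemma}

The proof is in Appendix \ref{app:profile}. Below, $w$ is the gain per unit of flux, and $Q/2$ is
the cost per growing cluster. The first inequality in \eqref{wQ} says that the gain exceeds the cost.

\section{Technical tools}\label{sec:tools}

In the next two subsections we are given the following data.
\begin{itemize}
\item Balls $\Ba(y_i,a)$, $1\le i\le J$, with $a<1$. We call them \emph{defects}, and $\cD$ is their union.
\item Finitely many balls $T_j=\Ba(x_j,r_j)$, $j\in I$, with $r_j\ge R/20$. The point $x_j$ is at
distance at least $18r_j$ from all the $y_i$ and all the other $x_l$.
\item A field $f\in L^2_{\rm loc}$, divergence free near the closure of the complement of all these balls.
\end{itemize}
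The components of $\cD$ and the $T_j$ are called \emph{terminals}. We assume that the flux out of a
terminal $T$ is $4\pi\nu(T)$, with $\nu(T)\in\mathbb Z$ and $\nu(T_j)=1$. We assume that
$\sum_T\nu(T)=k\ge1$, and we put $k'=k-|I|$.

\subsection{Cuts}

For a set $X$ of terminals let $\nu(X)=\sum_{T\in X}\nu(T)$ and
\[
\gamma(X)=\frac1{4\pi}\inf\int|f||\nabla\zeta| .
\]
The infimum is over compactly supported Lipschitz functions $0\le\zeta\le1$, equal to $1$ on the
terminals of $X$ and to $0$ on the others. Since $-\int f\cdot\nabla\zeta=4\pi\nu(X)$, we have
$\gamma(X)\ge|\nu(X)|$. Using $(\zeta-\zeta')_\pm$ as test functions gives
\begin{equation}\label{posi}
\gamma(X\setminus X')+\gamma(X'\setminus X)\le\gamma(X)+\gamma(X').
\end{equation}
A set $Y$ of components of $\cD$ is \emph{light} if $\gamma(Y)<1$. By integrality, $\nu(Y)=0$ in that
case. Let $Z$ be the set of terminals which belong to no light set. It contains all the $T_j$.

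\begin{lemma}\label{lem:cut}
We have $\nu(Z)=k$, and $\gamma(X)\ge|\nu(X\cap Z)|$ for every $X$. If $X$ meets $Z$ and contains no
$T_j$, then $\gamma(X)\ge1$.
\end{lemma}

\begin{proof}
The last claim is the definition of $Z$. The light sets cover exactly the complement of $Z$. If two
of them, $Y$ and $Y'$, overlap, then by \eqref{posi} one of the differences, say $Y\setminus Y'$, is
light. Replace $Y$ by it, which leaves the union unchanged. After finitely many steps the complement
of $Z$ is partitioned into light sets. Hence $\nu(Z)=k$.

Let $X_*$ minimize $\gamma$ among the sets having the same intersection with $Z$ as $X$. For $Y$ in the
partition, $\gamma(X_*\setminus Y)\ge\gamma(X_*)$. So \eqref{posi} gives
$\gamma(Y\setminus X_*)\le\gamma(Y)<1$. Therefore $\nu(Y\setminus X_*)=0=\nu(Y)$, and
$\nu(Y\cap X_*)=0$. We conclude that $\gamma(X)\ge\gamma(X_*)\ge|\nu(X_*)|=|\nu(X\cap Z)|$.
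\end{proof}

\subsection{Growth of balls}

Each terminal of $Z$ receives an \emph{initial centre}. It is $x_j$ for $T_j$, and the centre of one
of its defects otherwise. At time $t>0$, let $U_t$ be the union of the balls $\Ba(y,t)$ over all the
centres $y$ created so far.

From time $a$ on, we apply the following rule. When some $\Ba(y,t)$ meets a defect $\Ba(y_i,a)$ not
yet treated, we create a centre $y'$ on the segment $[y,y_i]$, at distance $\min(2a,|y-y_i|)$ from $y$.
Then $\Ba(y_i,a)\subset\Ba(y',t)$. Each defect is treated once.

Let $t_y$ be the creation time of $y$. For the initial centres we use the convention $t_{x_j}=r_j$,
and $t_y=a$ for the others. Define
\[
\tau(x)=\min_y\max(|x-y|,t_y).
\]
This function is Lipschitz, constant on each terminal, and $|\nabla\tau|\in\{0,1\}$ a.e. A centre
created at time $t$ is within $t$ of some $y_i$. Hence $\Ba(x_j,t)$ is a component of $U_t$ for
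$t\le2r_j$, and $\tau=\max(|x-x_j|,r_j)$ on $\Ba(x_j,2r_j)$. For $t\ge a$, the set $\{\tau\le t\}$ is
$U_t$ with the components $\Ba(x_j,t)$, $t<r_j$, removed.

Let $N(t)$ be the number of components of $U_t$. It is nonincreasing. We join each new centre to its
parent, by an edge of length at most $2a$. Whenever two components merge, at a time $t$, we join them
by an edge of length at most $2t$. At time $t$ this gives a forest with one tree per component. Its
total length is at most
\begin{equation}\label{forest}
2Ja+2\int_0^t\big(N(r)-N(t)\big)dr .
\end{equation}

For a component $G$ of $U_t$, let $\nu_G$ be the sum of $\nu(T)$ over the $T\in Z$ whose initial centre
is in $G$. Then $\sum_G\nu_G=k$. We put
\[
d(t)=\sum_G|\nu_G-1|\quad(t\ge a),\qquad d(t)=J+|k'|\quad(t<a).
\]
In both cases $|N(t)-k|\le d(t)$.

\begin{proposition}\label{prop:geo}
With $w,p$ evaluated at $\tau$ on the left side,
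\begin{align*}
\frac1{4\pi}\int\Big(w|\nabla\tau||f|-\frac{p^2}2|\nabla\tau|^2\Big)
\ge{}&k\int_0^\infty\Big(w-\frac Q2\Big)dt-\sum_{j\in I}\int_0^{r_j}\Big(w-\frac{t^2p^2}2\Big)dt\\
&+\frac1{12}\int_0^\infty Qd\,dt-Ca(J+|k'|).
\end{align*}
\end{proposition}

\begin{proof}
\emph{The perimeter.} Add a ball $\Ba(y,t)$ to a union $U$ which contains $\Ba(y',t)$, where
$|y-y'|=l\le2t$. The set $U\cap\Ba(y,t)$ contains the convex lens $\Ba(y,t)\cap\Ba(y',t)$, so its
perimeter is at least $4\pi t^2-2\pi tl$. By submodularity of the perimeter, $\Per U$ increases by at
most $2\pi tl$. Adding the balls along the forest and using \eqref{forest}, we find
\[
\Per U_t\le4\pi t\Big(\int_0^tN+Ja\Big).
\]
The coarea formula and $Q(0)=1$ then give
\begin{equation}\label{cost}
\frac1{4\pi}\int p^2|\nabla\tau|^2\le\int_0^\infty QN\,dt+Ja-\sum_j\int_0^{r_j}t^2p^2dt .
\end{equation}

\emph{The flux.} For $t>a$ and a component $G$ of $U_t$, let $\Gamma_G$ be the value of $\gamma$ on the
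set of terminals contained in $G$. If $G=\Ba(x_j,t)$ with $t<r_j$, we put $\Gamma_G=1$ instead. Let
$\Gamma(t)=\sum_G\Gamma_G$, and let $\Gamma(t)=|I|$ for $t<a$.

Except for finitely many $t$, the function $\min(1,(t+\epsilon-\tau)_+/\epsilon)$ splits, for small
$\epsilon$, into test functions with disjoint supports, one for each component of $\{\tau\le t\}$.
Letting $\epsilon\to0$ and integrating in $t$, we get
\begin{equation}\label{gain}
\frac1{4\pi}\int w|\nabla\tau||f|\ge\int_0^\infty w\Gamma\,dt-\sum_j\int_0^{r_j}w\,dt .
\end{equation}

\emph{Comparison.} Call $G$ \emph{screened} if it contains some $x_j$ and $\nu_G=0$. If $G$ is not
screened, Lemma \ref{lem:cut} gives $\Gamma_G\ge\max(1,\nu_G)$. Treating the cases $\nu_G\ge1$ and
$\nu_G\le0$ separately, we deduce from \eqref{wQ} that
\[
w\Gamma_G-\frac Q2\ge\nu_G\Big(w-\frac Q2\Big)+\frac Q6|\nu_G-1| .
\]
For screened $G$ this holds with an error $\frac23Q$.

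Let $t_0=R/20$, and let $n_-$ count the components of $U_{t_0}$ with $\nu_G<0$. There is no screened
component before $t_0$. A later one must contain one of these $n_-$ components. The total error is thus
at most $Cn_-/R$. On the other hand $d\ge n_-$ on $(a,t_0)$, so for large $R$ the error is at most
$\frac1{12}\int Qd$.

Finally, for $t<a$ we have $w\Gamma-\frac12QN\ge k(w-\frac12Q)-|k'|-J$. It remains to combine these
bounds with \eqref{cost} and \eqref{gain}.
\end{proof}

\subsection{Gluing}\label{sec:glue}

We call a configuration \emph{abelian} where $|\Phi|=1$ and $D\Phi=0$. There $B=f\Phi$. Let
$0\le\vartheta\le1$ be a cut-off with $|\nabla\vartheta|\lesssim1$, supported outside $S$, and put
\begin{equation}\label{abel}
A^\vartheta=A-\vartheta\,n\times Dn,\qquad\Phi^\vartheta=\big(h+\vartheta(1-h)\big)n .
\end{equation}
The new covariant derivative of $n$ is $(1-\vartheta)Dn$. So the new configuration is abelian where
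$\vartheta=1$, and by \eqref{f} its field $f$ is unchanged. We have
\[
D_i(n\times D_jn)-D_j(n\times D_in)=2D_in\times D_jn+n\times(F_{ij}\times n).
\]
Hence the new energy density is $\lesssim e+|D\Phi|^4$. By Lemma \ref{lem:reg}, the integral of the last
term is controlled by that of $e$ over a $4$-neighbourhood.

\begin{lemma}\label{lem:complete}
Consider finitely many disjoint balls. Each carries a configuration which is abelian, with
$\Phi\in H^2$, on its outer shell of thickness $1$. Let $O$ be the union of the open shells and of the
exterior of the balls. Let $g\in L^2(O)$ be divergence free and equal to $f$ on the shells.

Then there is a configuration on $\R^3$ which agrees with the given ones outside $O$, and which is
abelian on $O$ with $B=g\Phi$. Its charge is the flux of $g$ at infinity divided by $4\pi$.
\end{lemma}

\begin{proof}
The set $O$ retracts on a wedge of spheres. So $n$ extends from the inner halves of the shells to a unit
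field in $H^2_{\rm loc}(O)$. The field $g+\omega^0$ is divergence free, and by \eqref{f} it has no flux
through the shells. Hence it equals $\curl\alpha$ for some $\alpha\in H^1_{\rm loc}(O)$.

On each half shell $\alpha-n\cdot A$ is a gradient. Subtracting from $\alpha$ the gradient of a cut-off
primitive, we obtain $\alpha=n\cdot A$ near $\partial O$. Now take $\Phi=n$ and
$A=\alpha n-n\times\nabla n$ on $O$.
\end{proof}

\begin{lemma}\label{lem:sub}
For $k\ge1$ and $2\le m<\infty$ we have $E_m(k)\le kE_m(1)\le kE_*$. Also $E_\infty(k)\le kE_*$.
\end{lemma}

\begin{proof}
Take a regularised almost minimizer of charge one. By \eqref{abel} we make it abelian for
$|x|\ge\rho-1$, at a cost which tends to $0$ as $\rho\to\infty$. Place $k$ copies at points $z_j$, with
fields $f_j$, and let their mutual distances tend to infinity.

On $\Ba(z_j,2\rho)$ write $\sum_{l\ne j}f_l=\curl\alpha_j$, with $\|\alpha_j\|_{H^1}\to0$. Let $\zeta_j$
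be supported in that ball and equal to $1$ on $\Ba(z_j,\rho)$. Apply Lemma \ref{lem:complete} with
$g=\sum_jf_j-\sum_j\curl(\zeta_j\alpha_j)$. The energy tends to $k$ times that of one copy.

The configuration \eqref{radial} is admissible for every $m$. Starting from it, the construction
preserves $|\Phi|=1$.
\end{proof}

\section{Localisation of the energy}\label{sec:loc}

\subsection{Isolated monopoles}

Let $(A,\Phi)$ be regularised, of charge $k\ge1$. A point $x$ is an \emph{isolated site} if no $y\in S$
satisfies $L<|y-x|<R$, and if the flux of $f$ through that annulus is $4\pi$. Then $\Ba(x,L)$ meets $S$.
We use one of two families $(x_j)_{j\in I}$:
\begin{itemize}
\item the empty family;
\item for $k\ge2$, a \emph{maximal} family of isolated sites at mutual distances greater than $2L$.
\end{itemize}
Let $R_j\ge R$ be the distance from $x_j$ to $S\setminus\Ba(x_j,L)$. It is finite because $k\ge2$. We have
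$|x_j-x_l|\ge R_j-L$ for $l\ne j$. Put
\[
r_j=\frac{R_j}{20},\qquad\Omega=\R^3\setminus\bigcup_j\Ba(x_j,r_j-1),\qquad W=\int_\Omega e,\qquad k'=k-|I| .
\]
The balls $\Ba(x_j,9r_j)$ are disjoint. Also $W>0$, because the flux at infinity is not zero.

The first proposition compares an isolated monopole with the exact energy $E_m(1)$. It is proved in
Appendix \ref{app:iso}.

\begin{proposition}\label{prop:in}
For $1\le r\le R_j$,
\[
\int_{\Ba(x_j,r)}e\ge E_m(1)-\frac{2\pi}r-\frac C{r^2}.
\]
\end{proposition}

The second compares the rest of the configuration with the limit functional. Its errors involve only
the energy outside the isolated balls.

\begin{proposition}\label{prop:out}
Let $R$, and then $m$, be large. We have $|k'|\lesssim W$, and there is $\Lambda\ge0$ such that
\begin{equation}\label{out}
X:=W-k'E_*-\sum_j\frac{2\pi}{r_j}\ \ge\ \Lambda-C\sum_j\frac1{r_j^2}-C\Big(\eta+\frac1{R^2}\Big)W .
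\end{equation}
For the empty family the term $R^{-2}$ is absent. For a maximal family,
\begin{equation}\label{count}
k'\lesssim R\Lambda,\qquad\sum_j\frac1{r_j}\lesssim\Lambda+\frac WR .
\end{equation}
\end{proposition}

We first deduce the absence of binding from these two statements.

\subsection{Proof of Theorems \ref{thm:limit} and \ref{thm:main}}

With the empty family, \eqref{out} and \eqref{e} give $E_m(k)\ge(1-C\eta)kE_*$. Since $E_\infty\ge E_m$
for all $m$, Lemma \ref{lem:sub} yields $E_\infty(k)=kE_*$. It also yields
\begin{equation}\label{close}
0\le E_*-E_m(1)\le C\eta .
\end{equation}

Now let $k\ge2$, take a maximal family, and assume $\eta\le R^{-2}$. Since $r_j\ge R/20$, \eqref{count} gives
\[
\sum_jr_j^{-2}\lesssim\Lambda/R+W/R^2 .
\]
For large $R$, \eqref{out} thus implies $\Lambda\le2X+CW/R^2$. By the definition of $X$ and \eqref{count},
\[
W\le X+CR\Lambda+CW/R\le(1+2CR)X+C'W/R .
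\]
Hence $W\lesssim RX$. In turn $X>0$, $\Lambda\lesssim X$ and $\sum r_j^{-2}\lesssim X/R$.

We add Proposition \ref{prop:in}, with $r=r_j-1$, to the definition of $X$. The Coulomb tails $2\pi/r_j$
cancel. By \eqref{close}, replacing $k'E_*$ by $k'E_m(1)$ costs at most $C\eta W\lesssim X/R$. So, for $R$
large and now fixed,
\begin{equation}\label{final}
\cE_m(A,\Phi_0)\ge kE_m(1)+X-\frac{CX}R\ge kE_m(1)+\frac cRW>kE_m(1).
\end{equation}
With Lemma \ref{lem:sub}, this proves that $E_m(k)=kE_m(1)$ and that there is no minimizer. The vacuum is
a minimizer for $k=0$. The case $k=1$ is treated in Section \ref{sec:one}.

It remains to exclude a minimizer $(A,\Phi_0)$ of $E_\infty(k)$ for $k\ge2$. Regularise it for each finite
$m$. By \eqref{final} and \eqref{close}, $W\to0$ as $m\to\infty$. Thus $k'=0$ eventually, and
$\sum2\pi/r_j=W-X\to0$.

There are then at least two balls $\Ba(x_j,r_j)$, and their distance tends to infinity. Since $B\in L^2$ is
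fixed, $\int|B|^2\to0$ on one of them along a subsequence. Let $\zeta$ be a cut-off for that ball, equal to
$1$ on $\Ba(x_j,r_j/2)$. Then $\int\zeta q\to0$ by the Cauchy--Schwarz inequality. But
$\int\zeta q=-\int\nabla\zeta\cdot b=4\pi+O(k/r_j)$, a contradiction. \qed

\subsection{Proof of Proposition \ref{prop:out}}\label{sec:unit}

Let $T_j=\Ba(x_j,r_j)$ and $\Omega_1=\R^3\setminus\bigcup T_j$. Choose $0\le\vartheta\le1$, equal to $0$ on the
$T_j$ and to $1$ outside the $\Ba(x_j,2r_j)$, with $|\nabla\vartheta|^2\lesssim(1-\vartheta)r_j^{-2}$ in the
$j$-th annulus. Then $\int\vartheta q=4\pi k'-\int\nabla\vartheta\cdot(b-f)$, so $|k'|\lesssim W$.

\paragraph{A Higgs field of unit length outside small defects.}
For $\lambda\ge1$ let $\Phi_\lambda=\Phi+\Xi$ minimize $\int_\Omega|D\Phi_\lambda|^2+\lambda^2|\Xi|^2$, with no
boundary condition. Then $|\Phi_\lambda|\le1$, $\Delta_A\Phi_\lambda=\lambda^2\Xi$, and
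\begin{equation}\label{pyth}
\int_\Omega|D\Phi|^2=\int_\Omega|D\Phi_\lambda|^2+|D\Xi|^2+2\lambda^2|\Xi|^2 .
\end{equation}
The minimum is at most $2W$. From $\lambda/2$ to $\lambda$ it increases by at least
$\frac34\lambda^2\|\Xi\|_2^2$. We can therefore choose $\lambda\in[m^{1/4},m^{1/2}]$ with
$\lambda^2\|\Xi\|_2^2\lesssim W/\log m$.

Kato's inequality gives $(-\Delta+\lambda^2)|\Xi|\le|\Delta_A\Phi|$, and we know that $|\Xi|\le2$. By Lemma
\ref{lem:reg} it follows that $|\Xi|\lesssim\lambda^{-1/2}$ on $\overline{\Omega_1}\setminus S$. Put
$\kappa=1-\eta$. For large $m$, the set $\{|\Phi_\lambda|\le\kappa\}\cap\overline{\Omega_1}$ is thus contained in
$S$. Outside $S$, the fields $\Phi_\lambda$ and $\Phi$ have the same degrees.

Let $a=1/\lambda$, and let $(y_i)_{i\le J}$ be a maximal $a$-separated subset of that set. The balls
$\Ba(y_i,a)$ are our defects. Inequality \eqref{holder} of Appendix \ref{app:reg} gives
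\[
\eta^8\lesssim\lambda\int_{\Ba(y_i,2a)}\lambda^{-2}|B|^2+\lambda^2|\Xi|^2+\lambda^2m^{-2}V .
\]
These balls have bounded overlap. Hence
\begin{equation}\label{Ja}
Ja\lesssim\frac{\eta^{-8}W}{\log m}=\eta W .
\end{equation}

Let $\widetilde\Phi=\Phi_\lambda/\max(|\Phi_\lambda|,\kappa)$. It has unit length on $\Omega_1\setminus\cD$, and
$\kappa|D\widetilde\Phi|\le|D\Phi_\lambda|$. We write $\tilde b,\tilde q,\tilde f$ for its associated fields, and
\[
\tilde e=\tfrac12|B|^2+\tfrac12|D\widetilde\Phi|^2,\qquad
\ell_0=\tfrac12\big(|D\Phi_\lambda|^2-\kappa^2|D\widetilde\Phi|^2+|D\Xi|^2+|\Psi|^2\big)+V .
\]
By \eqref{pyth},
\begin{equation}\label{ell0}
\int_\Omega(\tilde e+\ell_0)\le(1+C\eta)W,\qquad e\lesssim\tilde e+\ell_0\quad\text{pointwise}.
\end{equation}
The defects, the $T_j$ and $\tilde f$ satisfy the assumptions of Section \ref{sec:tools}. Let $\tau$, $N$ and
$d$ be as constructed there.

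\paragraph{The energy identity.}
In this paragraph $s,s',w,p$ are evaluated at $\tau$. Put
\[
\sigma=\vartheta s,\qquad Y=s'\nabla\tau+w|\nabla\tau|\frac{\tilde b}{|\tilde b|},
\]
where the last fraction is read as $\nabla\tau$ if $\tilde b=0$. Since $p=s'+w$, we have
\[
|Y|^2=p^2|\nabla\tau|^2-\frac{s'}w|Y-p\nabla\tau|^2 .
\]
Moreover $Y=0$ a.e.\ on $\cD$, and $\widetilde\Phi\cdot D\widetilde\Phi=0$ outside $\cD$. Completing the squares,
we obtain on $\Omega_1$
\begin{equation}\label{identity}
\tilde e=\sigma\tilde q+\nabla s\cdot\tilde b+w|\nabla\tau||\tilde b|
+\frac{1-\sigma^2}2|D\widetilde\Phi|^2-\frac{p^2}2|\nabla\tau|^2+\ell_1,
\end{equation}
with
\[
\ell_1=\frac12\big|B-\sigma D\widetilde\Phi-Y\widetilde\Phi\big|^2+\frac{s'}{2w}|Y-p\nabla\tau|^2\ge0 .
\]

The function $\sigma$ vanishes on $\partial\Omega_1$. Both $1-\sigma$ and $\nabla\sigma$ are $O(|x|^{-2})$ at
infinity. So $\int\dv(\sigma\tilde b)=4\pi k$, that is
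\[
\int_{\Omega_1}\sigma\tilde q+\nabla s\cdot\tilde b=4\pi k+\int_{\Omega_1}\nabla\big((1-\vartheta)s\big)\cdot\tilde b .
\]
The last integrand lives in the annuli $r_j<|x-x_j|<2r_j$, where $\tilde b=\tilde f+\tilde\omega$. In the $j$-th
one, $\tilde f$ contributes $-4\pi s(r_j)$. There we also have
\[
\big|\nabla((1-\vartheta)s)\big|\le s^2(1-\vartheta)+Cr_j^{-2},\qquad1-\sigma^2\ge w+s^2(1-\vartheta).
\]
Hence the contribution of $\tilde\omega$ is absorbed by the term in $|D\widetilde\Phi|^2$, up to $CR^{-2}W$, and
$\frac12w|D\widetilde\Phi|^2$ is left. Outside $\cD$ we have $|\tilde b|+\frac12|D\widetilde\Phi|^2\ge|\tilde f|$.
Therefore
\[
\int_{\Omega_1}\tilde e\ge4\pi k-4\pi\sum_js(r_j)
+\int\Big(w|\nabla\tau||\tilde f|-\frac{p^2}2|\nabla\tau|^2\Big)+\int_{\Omega_1}\ell_1-\frac{CW}{R^2}.
\]
We now insert Proposition \ref{prop:geo}, and use \eqref{wQ}, \eqref{tail}, \eqref{Ja} and \eqref{ell0}. Recall
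that $\int_0^\infty Q=\int_0^\infty t^2p^2$ and $a|k'|\lesssim\eta W$. This gives \eqref{out}, with
\[
\Lambda=\int_0^\infty Qd\,dt+\int_{\Omega_1}\ell,\qquad\ell=\ell_0+\ell_1 .
\]

\paragraph{Most components are isolated monopoles.}
By the definition of $d$ on $(0,a)$, we have $|\cD|\lesssim Ja\lesssim\Lambda$. Since $N$ is nonincreasing and
$|N-k|\le d$,
\begin{equation}\label{N}
N(1)-k\lesssim\Lambda,\qquad k-N(t)\lesssim t\Lambda\ \ (t\ge1),\qquad\int_0^1\big(N(r)-N(1)\big)dr\lesssim\Lambda .
\end{equation}

Call a component of $U_{10R}$ \emph{plain} if it contains no $x_j$ and its tree has length at most $1$. There are
at least $k-CR\Lambda$ components, and at most $|I|$ of them contain some $x_j$. At most
$N(1)-N(10R)\lesssim R\Lambda$ of them underwent a merging after time $1$. By \eqref{forest} and \eqref{N}, the
trees of the others have total length $\lesssim\Lambda$. So there are at least $k'-CR\Lambda$ plain components.

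Let $z$ be an initial centre of a plain component. It is a point of $S$ with $|z-x_j|\ge\max(R_j,20R)$ for all
$j$. Hence $\vartheta=1$ on $\Ba(z,5R)$. On that ball, for $|x-z|\ge a$,
\[
|x-z|-1\le\tau(x)\le|x-z| .
\]
We claim that $\mu:=\int_{\Ba(z,5R)}(\ell+\mathbf 1_{\cD})\ge c$. These balls are disjoint, so the claim implies
$k'\lesssim R\Lambda$.

The constants in the proof of the claim are absolute. Where $\tau\ge L/5$ and $\vartheta=1$, we have
$s\ge\frac12$ and $p\lesssim L^{-2}$. The definition of $\ell_1$ then gives
\[
\tilde q\ge\tfrac14|D\widetilde\Phi|^2-C\ell,\qquad
|\tilde b|\lesssim L^{-2}+\ell^{1/2}+\mathbf 1_{\cD}|D\widetilde\Phi|,\qquad
e\lesssim|D\widetilde\Phi|^2+L^{-4}+\ell .
\]
For $\zeta\ge0$ supported in this region, $\int\zeta^2\tilde q=-2\int\zeta\nabla\zeta\cdot\tilde b$. Therefore
\begin{equation}\label{gap}
\int\zeta^2\big(e+|D\widetilde\Phi|^2\big)\lesssim\int\zeta^2(\ell+L^{-4})
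+\int\zeta|\nabla\zeta|\big(L^{-2}+\ell^{1/2}\big)+\int_{\cD}|\nabla\zeta|^2 .
\end{equation}
If $L/2\le|y-z|\le4R$, it follows that $\int_{\Ba(y,4)}e\lesssim L^{-2}+\mu+\mu^{1/2}$. For $L$ large and $\mu$
small this is less than $\varepsilon_0$, so $y\notin S$.

If also $\mu\le1/L$, then \eqref{gap} with a cut-off at scale $L$ gives
$\int_{L<|x-z|<2L}|D\widetilde\Phi|^2\lesssim1$. Let now $\zeta$ be radial about $z$ and decrease from $1$ to $0$
across that annulus. The flux of $f$ through the annulus is
\[
-\int\nabla\zeta\cdot\tilde f=-\int\nabla\zeta\cdot p(\tau)\nabla\tau+O(L^{-1})+O\big(C(L)\mu^{1/2}\big).
\]
Here we used both terms of $\ell_1$, and the fact that $s'/w$ is bounded below on $[L-1,2L]$.

With $\varphi(t)=\int_t^\infty p$, the main term is $-\int\varphi(\tau)\Delta\zeta$. Replacing $\tau$ by $|x-z|$
changes it by $O(L^{-1})$, and the result is $4\pi+O(L^{-1})$. The flux is a multiple of $4\pi$, so it equals
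$4\pi$ when $L$ is large and $\mu$ is small. Then $z$ is an isolated site, far from all the $x_j$. This
contradicts maximality and proves the claim.

\paragraph{The sum of the $1/r_j$.}
For each $j$ choose $z_j\in S$ with $|z_j-x_j|=R_j$.

Consider first the $j$ for which $z_j$ lies in some $\Ba(x_l,L)$. The components of $x_j$ and $x_l$ are distinct
at time $1$, and have merged by time $R_j$. So the number of such $j$ with $R_j\le t$ is at most
$2(N(1)-N(t))\le C\Lambda+2d(t)$. Integrating against $t^{-2}dt$ over $(R,\infty)$ gives
$\sum R_j^{-1}\lesssim\Lambda$ for these indices.

For the other $j$, the ball $\Ba(z_j,4)$ lies in $\Omega$ and has energy at least $\varepsilon_0$. The balls
$\Ba(x_j,9r_j)$ are disjoint. Hence a given point lies in $\Ba(z_j,4)$ for a bounded number of $j$ in each dyadic
range of $R_j$. Thus $\sum_jR_j^{-1}\mathbf 1_{\Ba(z_j,4)}\lesssim R^{-1}$. Integrating against $e$ gives
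$\sum R_j^{-1}\lesssim W/R$ for these indices. This completes the proof of \eqref{count}. \qed

\subsection{Existence of a minimizer in charge one}\label{sec:one}

Take a regularised minimizing sequence for $E_m(1)$, and the empty family. By \eqref{out},
$\Lambda\lesssim\eta$ far enough along the sequence. For large $m$, \eqref{N} and \eqref{forest} show that
$N(1)=1$ and that the whole forest has length at most $1$. After a translation, $\tau\ge|x|-1$ everywhere. Then
\eqref{gap} gives $S\subset\Ba(0,L)$.

Let $\zeta_\rho$ be a cut-off at scale $\rho>L$. Uniformly along the sequence,
\begin{equation}\label{tight}
-\int\nabla\zeta_\rho\cdot b=4\pi+O(1/\rho).
\end{equation}
We use Uhlenbeck's compactness theorem \cite{Uh}, in the form \cite[Theorem A$'$]{We}: a sequence of
$H^1_{\rm loc}$ connections on $\R^3$ with curvatures bounded in $L^2$ has a subsequence which, after
$H^2_{\rm loc}$ gauge transformations, converges weakly in $H^1_{\rm loc}$.

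In these gauges the Higgs fields are bounded in $H^1_{\rm loc}$, and we extract a weak limit. The energy is lower
semicontinuous, and $b=\Phi\cdot B$ converges weakly. So \eqref{tight} passes to the limit, which has charge one
and is a minimizer. \qed

\appendix
\section{Estimates: proof of Lemma \ref{lem:reg}}\label{app:reg}

All constants here are absolute. Let $|\Phi|\le1$ and $\Phi\in H^2_{\rm loc}$, and let $\zeta$ be supported in a
ball of radius at most $3$. Integrating by parts twice and using $[D_i,D_j]=F_{ij}\times$, we get
\begin{equation}\label{bochner}
\int\zeta^2|DD\Phi|^2\lesssim\int\zeta^2\big(|\Delta_A\Phi|^2+|B|^2\big)+\int|\nabla\zeta|^2|D\Phi|^2,
\end{equation}
provided $\|B\|_{L^2}$ is small on that ball. The smallness serves to absorb the additional term
$\int\zeta^2|B||D\Phi|^2\lesssim\|B\|_{L^2}\|\nabla(\zeta|D\Phi|)\|_2^2$.

We deduce that, for every $a>0$,
\begin{equation}\label{holder}
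(1-h(y))^8\lesssim\int_{\Ba(y,2a)}a|B|^2+a|\Delta_A\Phi|^2+a^{-3}(1-h)^2 .
\end{equation}
By scaling we take $a=1$. We may assume that the first two terms are small. Testing $\Delta_A\Phi$ against
$\zeta^2\Phi$ bounds $D\Phi$ locally in $L^2$. Then \eqref{bochner} bounds $\nabla h$ in $L^6(\Ba(y,1))$, so $h$
is bounded in $C^{1/2}$. Thus $1-h\ge\frac12(1-h(y))$ on a ball of radius $c(1-h(y))^2$, which gives
\eqref{holder}.

Let now $\varepsilon=\int_{\Ba(y,4)}e<\varepsilon_0$.

\paragraph{Monotonicity.}
Let $e_\Phi=\frac12|D\Phi|^2+V$. By \eqref{EL}, the tensor $D_i\Phi\cdot D_j\Phi-\delta_{ij}e_\Phi$ has divergence
$O((|B|+|\Psi|)|D\Phi|)$. Its trace is $-e_\Phi-2V$. For $x\in\Ba(y,3)$ and $r\le1$, put
$\Theta(r)=r^{-1}\int_{\Ba(x,r)}e_\Phi$. Pohozaev's identity gives
$\Theta'\ge-C(\varepsilon\Theta/r)^{1/2}$. Hence $\Theta(r)\lesssim\varepsilon$ for all $r\le1$.

Now \eqref{holder} with $a=1/m$, together with \eqref{EL}, gives $(1-h)^8\lesssim\varepsilon$. So $h\ge\frac12$ on
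$\Ba(y,3)$.

\paragraph{Second derivatives.}
Let $2\le\rho<\rho'\le3$ and $\mathcal G(\rho)=\int_{\Ba(y,\rho)}|DD\Phi|^2<\infty$. Let $\zeta=1$ on
$\Ba(y,\rho)$, with support in $\Ba(y,\frac{\rho+\rho'}2)$. We have
$-\Delta v+m^2h^2v=|D\Phi|^2+\Phi\cdot\Psi$. Testing with $m^2\zeta^2v$ and using \eqref{EL}, we find
\[
\int\zeta^2|\Delta_A\Phi|^2\lesssim\int\zeta^2|D\Phi|^4+\frac{\varepsilon}{(\rho'-\rho)^2}.
\]

Let $g=\zeta_1|D\Phi|$, where $\zeta_1=1$ on the support of $\zeta$ and $\zeta_1$ is supported in
$\Ba(y,\rho')$. We use Hedberg's argument. The mean of $g$ over a ball of radius $r$ centred in $\Ba(y,3)$ is
$\lesssim\varepsilon^{1/2}/r$. So $g\lesssim\varepsilon^{1/2}/r+r\mathcal M|\nabla g|$ for all $r>0$, where
$\mathcal M$ is the maximal function. Optimizing in $r$ gives $\int g^4\lesssim\varepsilon\int|\nabla g|^2$. With
\eqref{bochner} we obtain
\[
\mathcal G(\rho)\le C\varepsilon\,\mathcal G(\rho')+\frac{C\varepsilon}{(\rho'-\rho)^2}.
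\]
For small $\varepsilon_0$, iteration along the radii $3-2^{-i}$ gives $\mathcal G(2)\lesssim\varepsilon$. The $L^6$
bound follows from Sobolev's inequality. Finally $h$ is bounded in $C^{1/2}$ and $\int(1-h)^2\lesssim m^{-2}$, so
$(1-h)^8\lesssim m^{-2}$ as above. \qed

\section{Proof of Lemma \ref{lem:profile}}\label{app:profile}

The direct method and truncation give a minimizer with $0\le K\le1$. It solves $K''=K(1-p)$, so $0<K<1$ on
$(0,\infty)$. Also $K,K'\to0$ at infinity.

Near $0$ we have $(1-K)''\ge\frac32t^{-2}(1-K)-1$. The maximum principle gives $1-K\lesssim t^{3/2}$. Then $K''$
is integrable near $0$, and $K'(0)=0$.

The derivative of $K^2-K'^2+\frac12t^2p^2$ is $-tp^2$. Therefore
\begin{equation}\label{Q}
Q=K^2w+\tfrac12(1-K^2)p,\qquad Q(0)=1 .
\end{equation}
By its definition $Q$ is comparable to $(1+t^2)^{-1}$.

The equation also gives $s'=p-w$ and
\[
(t^4p')'=-2t^2\big(K'^2+K^2+t^2p^2\big).
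\]
As $t^4p'\to0$ at $0$, we get $p'<0$. Next $(K^2s')'=K^2p'<0$, and $K^2s'\to0$ at infinity, so $s'>0$. If $s$
exceeded $1$, the inequality $s'\ge s^2-1$ would make it blow up in finite time. Hence $s$ increases from $0$ to
a limit, which must be $1$. In particular $K$ decays exponentially.

Since $s$ increases, $1-K^2=\int_0^t2sK^2<2ts$, that is $tp<2s$. Let $z=w-\frac23Q$. At a point where $z\le0$,
\eqref{Q} gives $Q\le p/2$, and so $w\le p/3$. At such a point
\[
z'=2s(w-p)+\tfrac23tp^2\le\tfrac23p(tp-2s)<0 .
\]
As $z\to0$ at infinity, there is no such point. This proves the inequality in \eqref{wQ}.

Multiplying the equation by $K$ gives $\int(K'^2+K^2)=\int K^2p$. Thus $E_*=4\pi\int(p-\frac12t^2p^2)$. The
formula in \eqref{wQ} and \eqref{tail} now follow from $w=p-s'$ and $\int_0^\infty Q=\int_0^\infty t^2p^2$. \qed

\section{Localisation of an isolated monopole: proof of Proposition \ref{prop:in}}\label{app:iso}

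We take $x_j=0$ and put
\[
\delta(r)=E_m(1)-\frac{2\pi}r-\int_{\Ba(0,r)}e .
\]
We must show that $\delta(r)\lesssim r^{-2}$. Let $f_C=x/|x|^3$. For $L<\rho<r\le R_j$ define
\[
G(\rho,r)=\int_{\rho<|x|<r}\tfrac12|B-f_Cn|^2+\tfrac12|D\Phi|^2+V+\tfrac12|\Psi|^2 .
\]
We have $n\cdot B=f+\omega$, and the flux of $f$ is $4\pi$. Expanding the square gives
\begin{equation}\label{drop}
\delta(\rho)-\delta(r)=\big(1+O(\rho^{-2})\big)G(\rho,r).
\end{equation}

Let $\theta$ be a small absolute constant, and assume $\varepsilon_0\le\theta^6$. Let $r\ge r_0$, where $r_0$ is
large in terms of $\theta$ and $L$. Write $G=G(\theta r,r)$. Below $C$ is absolute, and $C_\theta$ depends on
$\theta$. By averaging, there is $\rho\in[2\theta r,3\theta r]$ such that
\begin{equation}\label{shell}
\int_{||x|-\rho|<10}e\le\frac{CG}{\theta r}+\frac{C_\theta}{r^2}.
\end{equation}

\paragraph{A competitor of charge one.}
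By \eqref{abel} we make the configuration abelian on $\rho-1\le|x|\le\rho$, without changing it for
$|x|\le\rho-2$. The cost is at most a constant times \eqref{shell}.

On $|x|>\rho$, let $H=\nabla\phi\in L^2$ be the harmonic field with the same normal trace as $f-f_C$, where
$\phi\to0$ at infinity. This trace has mean zero, so $H$ is orthogonal to $f_C$. Apply Lemma \ref{lem:complete}
with $g=f_C+H$ outside the ball. The resulting configuration has charge one, so its energy is at least
$E_m(1)$. This means that
\begin{equation}\label{comp}
\delta(\rho)\le\tfrac12\|H\|_2^2+\frac{CG}{\theta r}+\frac{C_\theta}{r^2}.
\end{equation}

\paragraph{The energy of $H$.}
Since $\phi$ has no monopole term, $|\phi|+|x||H|\le C\rho^{3/2}|x|^{-2}\|H\|_2$ for $|x|\ge2\rho$. Let $\zeta=1$
for $|x|\le r/4$ and $\zeta=0$ for $|x|\ge r/2$. The field $H$ is orthogonal to $\nabla((1-\zeta)\phi)$. Hence
\[
\|\nabla(\zeta\phi)\|_2^2\le(1+C\theta^3)\|H\|_2^2,\qquad
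\|H\|_2^2=\int_{|x|>\rho}(f-f_C)\cdot\nabla(\zeta\phi).
\]
It follows that
\[
\|H\|_2\le(1+C\theta^3)\Big(\sqrt{2G(\rho,r)}+\|\omega\|_{L^2(\rho<|x|<r/2)}\Big).
\]

By Lemma \ref{lem:reg}, the integral of $|\omega|^2$ over $\Ba(y,1)$ is at most $C(\int_{\Ba(y,4)}e)^2$. The last
energy is at most $\varepsilon_0$. It is also at most twice the contribution of $\Ba(y,4)$ to $G$, plus
$C|y|^{-4}$. Summing over unit balls gives $\|\omega\|_2^2\le C\varepsilon_0G+C_\theta r^{-5}$. Therefore
\[
\tfrac12\|H\|_2^2\le G(\rho,r)+C\big(\theta^3+\theta^{-3}\varepsilon_0\big)G+C_\theta r^{-5}.
\]

\paragraph{Conclusion.}
We combine this with \eqref{comp} and \eqref{drop}. The terms $G(\rho,r)$ cancel, and we get
$\delta(r)\le C\theta^3G+C_\theta r^{-2}$. If $\delta(r)>0$, then $G\le2\delta(\theta r)$ by \eqref{drop}. Choosing
$\theta$ with $4C\theta\le1$, we obtain
\[
r^2\delta(r)_+\le\tfrac12(\theta r)^2\delta(\theta r)_++C_\theta\qquad(r_0\le r\le R_j).
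\]
Since $\delta\le E_m(1)\le E_*$ for $r\le r_0$, iteration shows that $r^2\delta(r)_+$ is bounded. \qed

\end{document}
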